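\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{TheoremA}{Theorem \ref{pisot}}
\newtheorem*{TheoremB}{Theorem \ref{sadic}}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ab}{\operatorname{ab}}

\begin{document}

\title{Irreducible Pisot substitutions have discrete spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Pisot substitution conjecture: if the incidence matrix of a primitive substitution has irreducible characteristic polynomial and its leading eigenvalue is a Pisot number, then the associated subshift has discrete spectrum. There is no restriction on the number of letters or on the determinant. We also prove discrete spectrum for S-adic subshifts with rationally independent letter frequencies under a condition of recurrence and balance. This removes the coincidence hypothesis from a theorem of Berth\'e, Steiner and Thuswaldner. Both results come from one statement about translation-invariant equivalence relations on the edges of $\Z^d$, which is proved using a determinant of Laurent polynomials.
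\end{abstract}

\maketitle

\section*{Introduction}

A \textbf{substitution} $\tau$ on a finite alphabet $\A$ is a rule replacing each letter by a nonempty word. The bi-infinite sequences whose subwords all occur in the words $\tau^n(a)$ form a subshift $X_\tau$. Much of its behavior is governed by the \textbf{incidence matrix} $M$, whose column $a$ counts the letters of $\tau(a)$. If some power of $M$ is positive, then $\tau$ is called \textbf{primitive}, and $X_\tau$ is minimal and carries exactly one invariant probability measure \cite{Q}. One says that $X_\tau$ has \textbf{discrete spectrum} if the eigenfunctions of the shift span $L^2$ of this measure. By the Halmos--von Neumann theorem, the shift is then a compact group rotation up to measurable isomorphism.

A primitive substitution is \textbf{irreducible Pisot} if the characteristic polynomial of $M$ is irreducible over $\mathbb{Q}$ and every eigenvalue but the largest has modulus less than $1$. The \textbf{Pisot substitution conjecture} asserts that all such substitutions have discrete spectrum. It grew out of Rauzy's study \cite{R} of the substitution $1 \mapsto 12$, $2 \mapsto 13$, $3 \mapsto 1$. We refer to \cite{ABBLS} for a survey, and recall the results closest to ours.

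\begin{enumerate}
\item The conjecture is true on two letters (\cite{BD}, \cite{HS}).
\item It is true for $\beta$-substitutions, and for substitutions which are injective on initial letters and constant on final letters (\cite{B18}, \cite{B16}).
\item Individual substitutions can be tested with the balanced pair and overlap algorithms (\cite{SS}).
\item The associated tiling flow is always an almost everywhere $c$-to-one extension of a group rotation. The integer $c$ is called the \textbf{coincidence rank}, and the conjecture amounts to $c = 1$ (\cite{BK}, \cite{BBK}; see also \cite{IR}).
\item Irreducibility cannot be omitted, as the Thue--Morse substitution shows, nor replaced by its cohomological analogue (\cite{BBJS}).
\end{enumerate}

To our knowledge, the general case has remained open on every alphabet of three or more letters.

The same question can be asked for \textbf{S-adic} subshifts, in which the powers of $\tau$ are replaced by compositions $\tau_0 \circ \cdots \circ \tau_{n-1}$. There the role of the Pisot property is played by \textbf{balance}, meaning that words of equal length have letter counts which differ by a bounded amount. Berth\'e, Steiner and Thuswaldner \cite{BST} proved discrete spectrum for a class of recurrent, balanced sequences of unimodular substitutions under an additional coincidence condition, and conjectured that this condition is unnecessary. The two-letter case was treated in \cite{BMST}. Almost-everywhere results for continued fraction algorithms appear in \cite{BST2}, and they take as input one substitution already known to have discrete spectrum.

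We prove two theorems. In the second, $X^{(n)}$ is the subshift generated by $\tau_n, \tau_{n+1}, \ldots$; the remaining terms are defined in Section~\ref{defs}.

\begin{TheoremA}
If $\tau$ is an irreducible Pisot substitution, then $X_\tau$ has discrete spectrum.
\end{TheoremA}

\begin{TheoremB}
Let $(\tau_n)_{n \geq 0}$ be a primitive sequence of substitutions on $\A$ with nonsingular incidence matrices. Suppose that there are $C$ and $m_0 < m_1 < \cdots$ such that, for every $k$, $X^{(m_k)}$ is $C$-balanced and $(\tau_0, \ldots, \tau_{m_k - 1})$ is a suffix of $(\tau_0, \ldots, \tau_{m_{k+1} - 1})$. If the letter frequencies of $X = X^{(0)}$ are rationally independent, then $X$ is uniquely ergodic and has discrete spectrum.
\end{TheoremB}

The proof of Theorem~\ref{pisot} also settles the strong coincidence conjecture (Remark~\ref{coinc}). Theorem~\ref{sadic} covers the setting of the main theorem of \cite{BST}, with no assumption of coincidence or unimodularity, and it yields an almost-everywhere statement when the second Lyapunov exponent is negative (Corollary~\ref{ae}). The conjecture in \cite{BST} is formulated with a weaker balance hypothesis than the theorem there, and we do not decide that version; see Remark~\ref{bst}.

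Our starting point is the method by which Creutz and Pavlov \cite{CP} proved discrete spectrum for infinite transitive subshifts whose word complexity satisfies $\limsup p(n)/n < 4/3$. They write a point as a concatenation of long blocks, and observe that suitable shifts of it are obtained by exchanging adjacent blocks. It then suffices to show that the words $vw$ and $wv$ differ in few places when $v$ and $w$ are blocks. For their explicit two-letter substitutions, they count the differences by induction. Lemma~\ref{swap} is a version of their reduction for any alphabet.

For an arbitrary Pisot substitution no such count is available, so we exchange larger objects. Draw words as paths in $\Z^d$, where $d = |\A|$, and take $c$ paths running side by side, no two of which ever coincide under substitution. Since $c$ is the coincidence rank, this bundle already represents every possible outcome of repeated substitution. Exchanging two pieces of the bundle with matching ends therefore has no effect in the limit. Now regard each piece as a vector of $d$ Laurent polynomials. Irreducibility provides $d$ pieces whose determinant is nonzero, and Cramer's rule transfers the conclusion from pieces of the bundle to single letters.

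The picture of words as lattice paths is taken from \cite{AI}, \cite{BD} and \cite{BK}, and their encoding by Laurent polynomials is the abelianized calculus of Fox \cite{F}. The coincidence rank and the existence of $c$ noncoincident paths are due to Barge and Kwapisz \cite{BK} (see \cite{BBK} for general determinant), and Barge \cite{B15} treats such a family as a single tiling. We reprove what we need from these works. The new ingredient is Proposition~\ref{key}.

\section{Definitions and preliminaries}\label{defs}

Throughout, $\A$ has $d \geq 2$ letters, the case of one letter being trivial. We write $(\delta_a)_{a \in \A}$ for the standard basis of $\R^d$, and measure distances in the supremum norm. A word $w$ has length $|w|$ and \textbf{abelianization} $\ab(w) = \sum_i \delta_{w_i}$. The shift on $\A^\Z$ is denoted by $\sigma$. A \textbf{subshift} is a nonempty closed shift-invariant set $X$, and $L(X)$ is the set of words occurring in its points.

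For a positive integer $C$, we call $X$ \textbf{$C$-balanced} if $\|\ab(v) - \ab(w)\| \leq C$ whenever $v, w \in L(X)$ have equal length. Averaging over $v$ with respect to an invariant measure then gives a probability vector $u$, the vector of \textbf{letter frequencies}, with
\[
\|\ab(w) - |w|u\| \leq C \quad \text{for all } w \in L(X).
\]
Conversely, if $\ab(L(X))$ lies within bounded distance of $\R u$ for a probability vector $u$, then $X$ is $C$-balanced for some $C$ and has letter frequencies $u$.

A substitution $\tau$ acts on words and sequences by concatenation, and its incidence matrix satisfies $\ab(\tau(w)) = M\ab(w)$. For a sequence $(\tau_n)_{n \geq 0}$ with matrices $M_n$, we set
\[
\tau_{[k,n)} = \tau_k \circ \cdots \circ \tau_{n-1}, \qquad M_{[k,n)} = M_k \cdots M_{n-1}, \qquad \rho_n = \tau_{[0,n)}.
\]
The sequence is \textbf{primitive} if for each $k$ some $M_{[k,n)}$ is positive. The subshift $X^{(k)}$ consists of the sequences each of whose subwords occurs in some $\tau_{[k,n)}(a)$. For a primitive sequence the following facts are standard (see \cite{BeD}). Each $X^{(k)}$ is minimal, its language contains all the words $\tau_{[k,n)}(a)$, and the entries of $M_{[k,n)}$ tend to infinity with $n$. Moreover, the points of $X^{(0)}$ are exactly the shifts of the sequences $\rho_k(y)$ with $y \in X^{(k)}$.

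For a substitution $\rho$, the words $\rho(ab)$ and $\rho(ba)$ have the same length, and we define
\[
\Delta(\rho) = \frac{\max_{a,b} \#\{i : \rho(ab)_i \neq \rho(ba)_i\}}{\min_a |\rho(a)|}.
\]
The next lemma adapts the mean almost periodicity argument of \cite{CP}.

\begin{lemma}\label{swap}
Let $X$ be a subshift and fix $C$. Suppose that for every $\epsilon > 0$ there are a substitution $\rho$ with $\Delta(\rho) < \epsilon$ and a $C$-balanced subshift $Y \subset \A^\Z$ such that each point of $X$ is a shift of a point of $\rho(Y)$. Then every ergodic measure on $X$ has discrete spectrum.
\end{lemma}

\begin{proof}
Fix $\epsilon$, $\rho$ and $Y$, and put $C' = 2(dC+1)^2$ and $L = \min_a |\rho(a)|$. Let $y, y' \in Y$. For each $j \geq 0$, balance allows us to choose a word $B_j$ of length $dC$ with
\[
\ab(B_j) = \ab(y_{[0,j)}) - \ab(y'_{[0,j)}) + (C, \ldots, C).
\]
The words $B_j y_j$ and $y'_j B_{j+1}$ have the same abelianization, so they are related by at most $(dC+1)^2$ exchanges of adjacent letters. Applying this for $j = 0, \ldots, n-1$ turns $B_0 y_{[0,n)}$ into $y'_{[0,n)} B_n$. Also, $dCn$ exchanges turn $y_{[0,n)} B_0$ into $B_0 y_{[0,n)}$. Each exchange alters the image under $\rho$ in fewer than $\epsilon L$ positions. Hence $\rho(y)$ and $\rho(y')$ differ in at most $C' \epsilon nL$ of the positions $0, \ldots, nL - 1$. The nonnegative positions where they differ thus have upper density at most $C'\epsilon$.

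Let $\mu$ be ergodic and let $x$ be generic for $\mu$. After a shift, $x = \rho(y)$ with $y \in Y$. For $s = |\rho(y_{[0,k)})|$ we have $\sigma^s x = \rho(\sigma^k y)$, and so
\[
\mu(\{x' \in X : x'_0 \neq x'_s\}) \leq C' \epsilon.
\]
These integers $s$ have bounded gaps. Since $\epsilon$ is arbitrary, the indicator of each set $\{x' : x'_0 = a\}$ has precompact orbit in $L^2(\mu)$. Bounded functions with precompact orbit form a shift-invariant algebra, so all indicators of cylinders have this property. A function with precompact orbit lies in the closed span of the eigenfunctions, which is therefore all of $L^2(\mu)$.
\end{proof}

We next describe the geometric setting. An \textbf{edge} is a pair $e = (p,a) \in \Z^d \times \A$, thought of as the segment from $p$ to $p + \delta_a$ with label $a$. Its translates are $e + m = (p+m, a)$ for $m \in \Z^d$. A \textbf{path} is a finite sequence of edges, each starting where the previous one ends. A path is determined by its first vertex and the word it spells.

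\begin{definition}
A \textbf{height function} is a linear map $h : \R^d \to \R$ which is injective on $\Z^d$ and satisfies $h(\delta_a) > 0$ for all $a$. The \textbf{shadow} of $e = (p,a)$ is the interval $I(e) = [h(p), h(p + \delta_a))$, and $e$ lies \textbf{over} $t$ if $t \in I(e)$.
\end{definition}

The shadows of the edges of a path $\gamma$ partition an interval $I(\gamma)$. For $t \in I(\gamma)$, we write $\gamma(t)$ for the edge of $\gamma$ over $t$. A \textbf{$c$-stack} is a tuple of edges $T = (e_1, \ldots, e_c)$ for which $I(T) = \bigcap_i I(e_i)$ is nonempty. This is a half-open interval, so it has positive length.

\begin{lemma}\label{tube}
Let $u$ be a probability vector and $h$ a height function with $h(u) \geq \kappa \max_a h(\delta_a)$, where $\kappa > 0$. If two edges over the same point start at vertices $p, q$ within distance $K$ of $\R u$, then $\|p - q\| \leq 2K + (1 + 2dK)/\kappa$.
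\end{lemma}

\begin{proof}
Put $H = \max_a h(\delta_a)$ and write $p - q = su + r$ with $\|r\| \leq 2K$. Then $|h(p-q)| \leq H$ and $|h(r)| \leq 2dKH$, so $|s| \leq (1 + 2dK)/\kappa$.
\end{proof}

One may always take $\kappa = \min_a h(\delta_a)/\max_a h(\delta_a)$. If $u$ is positive, one may instead take $\kappa = \min_a u_a$, which does not depend on $h$.

\begin{definition}
Given a height function $h$, an \textbf{invariant relation} is a family $(\sim_t)_{t \in \R}$, where $\sim_t$ is an equivalence relation on the set of edges over $t$, such that each set $\{t : e \sim_t f\}$ is Borel and
\[
e \sim_t f \iff e + m \sim_{t + h(m)} f + m \qquad (m \in \Z^d).
\]
A stack $T$ is \textbf{separated} if its entries are pairwise inequivalent under $\sim_t$ for Lebesgue almost every $t \in I(T)$.
\end{definition}

The number of classes of $\sim_t$ is a Borel function of $t$ which is invariant under translation by the dense group $h(\Z^d)$. It is therefore constant almost everywhere. We call this constant, which may be infinite, the \textbf{rank} of the relation.

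\section{Structure of invariant relations}

The following proposition says that a long bundle of paths in a totally irrational direction can represent each class exactly once only if there is a single class. No substitution appears in it.

\begin{proposition}\label{key}
Let $u$ be a probability vector with rationally independent coordinates, and let $K > 0$ and $c \geq 1$. There exists $N = N(u,K,c)$ with the following property. Let $h$ be a height function and $\sim$ an invariant relation of rank $c$. Suppose that there are paths $\gamma_1, \ldots, \gamma_c$ and an interval $J \subset \bigcap_i I(\gamma_i)$ such that
\begin{itemize}
\item all vertices of the paths are within distance $K$ of $\R u$;
\item $J$ contains the heights of at least $N$ vertices of $\gamma_1$; and
\item for almost every $t \in J$, the edges $\gamma_1(t), \ldots, \gamma_c(t)$ are pairwise inequivalent under $\sim_t$.
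\end{itemize}
Then $c = 1$.
\end{proposition}

We need two lemmas. The first will supply $d$ independent pieces of the bundle.

\begin{lemma}\label{color}
Let $u$ and $K$ be as above and let $Q \geq 1$. There exists $N$ such that, whenever $N$ consecutive vertices of a path lie within distance $K$ of $\R u$ and are colored with $Q$ colors, some $d+1$ affinely independent vertices have the same color.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples for all $N$, and translate them to start at the origin. By K\"onig's lemma, there is an infinite colored path within distance $2K$ of $\R u$ in which no color class contains $d+1$ affinely independent points. Each class then lies in a hyperplane $\{p : w \cdot p = b\}$ with $w \in \Z^d \setminus \{0\}$. Since $w \cdot u \neq 0$, such a hyperplane meets the $2K$-neighborhood of $\R u$ in a bounded set. The path therefore has finitely many vertices, a contradiction.
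\end{proof}

Now fix $h$ and $\sim$. Let $R = \Z[z_a^{\pm 1} : a \in \A]$ be the ring of Laurent polynomials, with monomials $z^m$ for $m \in \Z^d$. A \textbf{chain} is a finite integer combination of edges, and a path is identified with the sum of its edges. With $z^m e = e + m$, the chains form a free $R$-module with basis $(0,a)$, $a \in \A$, which we identify with $R^d$. The \textbf{boundary} is the $R$-linear map
\[
\partial : R^d \to R, \qquad \partial(p,a) = z^{p + \delta_a} - z^p.
\]
A path from $p$ to $q$ has boundary $z^q - z^p$, and setting every $z_a = 1$ in its coordinates gives the vector $q - p$.

Let $\mathcal{F}$ be the group of measurable integer-valued functions $\varphi(t,e)$, defined for edges $e$ and $t \in I(e)$. Two functions are identified if they agree outside a null set of $t$. This is an $R$-module under
\[
(z^m \varphi)(t,e) = \varphi(t - h(m), e - m).
\]
For an interval $U$, we let $1_U \in \mathcal{F}$ be the indicator of the condition $t \in U$, so that $z^m 1_U = 1_{U + h(m)}$. For an edge $f$, define
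\[
F(f)(t,e) = \begin{cases} 1 & \text{if } t \in I(f) \text{ and } f \sim_t e, \\ 0 & \text{otherwise,} \end{cases}
\]
and extend $F$ additively to chains. Invariance of the relation says exactly that $F : R^d \to \mathcal{F}$ is $R$-linear.

\begin{lemma}\label{torsion}
If $Z$ is a chain, $D \in R$ is nonzero and $F(DZ) = 0$, then $F(Z) = 0$.
\end{lemma}

\begin{proof}
Let $\varphi = F(Z)$, and let $E$ be the set of $t$ for which $\varphi(t, \cdot)$ is not identically zero. This set is bounded because $Z$ involves finitely many edges. Suppose that it has positive measure, and let $t_*$ be its essential infimum.

Write $D = \sum_m D_m z^m$. Since $h$ is injective on $\Z^d$, there are an exponent $m_*$ of $D$ and $\epsilon > 0$ such that all other exponents satisfy $h(m) \geq h(m_*) + \epsilon$. For almost every $t < t_* + \epsilon$ and every $e$ over $t$,
\[
(D\varphi)(t + h(m_*), e + m_*) = D_{m_*} \varphi(t,e),
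\]
because the other terms evaluate $\varphi$ at heights below $t_*$. As $E \cap [t_*, t_* + \epsilon)$ has positive measure, $D\varphi \neq 0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
The vector $u$ is positive, since its coordinates are rationally independent. By Lemma~\ref{tube}, the $c$-stacks whose edges start within distance $K$ of $\R u$ fall into at most $Q = Q(u,K,c)$ translation classes. Take $N$ from Lemma~\ref{color}.

Color each vertex $p$ of $\gamma_1$ with $h(p) \in J$ by the translation class of the stack
\[
T(p) = \big(\gamma_1(h(p)), \ldots, \gamma_c(h(p))\big).
\]
We obtain affinely independent vertices $p_0, \ldots, p_d$ of one color, numbered so that $p_0$ has the least height. The vectors $v_j = p_j - p_0$, $1 \leq j \leq d$, are linearly independent. Since the first entry of $T(p)$ starts at $p$, we have $T(p_j) = T(p_0) + v_j$.

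Put $t_0 = h(p_0)$ and $T(p_0) = (f_1, \ldots, f_c)$, and let $q_i$ be the initial vertex of $f_i$. The path $\gamma_i$ contains $f_i$ and, further on, $f_i + v_j$. Let $\gamma_{ij}$ be the part of $\gamma_i$ from $q_i$ to $q_i + v_j$, and set
\[
B_j = \sum_{i=1}^c \gamma_{ij} \in R^d, \qquad P = \sum_{i=1}^c z^{q_i} \in R.
\]
Then $P \neq 0$, and
\begin{equation}\label{bdry}
\partial B_j = (z^{v_j} - 1) P.
\end{equation}

\begin{claim}
There is $g \in \mathcal{F}$ such that $F(B_j) = (1 - z^{v_j}) g$ for all $j$.
\end{claim}

\begin{proof}
Let $g_i = 1_{[h(q_i), t_0)} F(f_i)$. The interval $[h(q_i), t_0)$, which may be empty, is contained in $I(f_i)$. Since $f_i$ and $f_i + v_j$ are both edges of $\gamma_i$,
\[
g_i = 1_{[h(q_i), t_0)} F(\gamma_i), \qquad z^{v_j} g_i = 1_{[h(q_i) + h(v_j),\, t_0 + h(v_j))} F(\gamma_i).
\]
Also $F(\gamma_{ij}) = 1_{[h(q_i),\, h(q_i) + h(v_j))} F(\gamma_i)$. Comparing the intervals gives
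\begin{equation}\label{piece}
F(\gamma_{ij}) = (1 - z^{v_j}) g_i + 1_{[t_0,\, t_0 + h(v_j))} F(\gamma_i).
\end{equation}
For almost every $t \in J$, the relation $\sim_t$ has exactly $c$ classes and the $c$ edges $\gamma_i(t)$ are pairwise inequivalent. Each edge over such a $t$ is equivalent to exactly one of them, so $1_J \sum_i F(\gamma_i) = 1_J$. The interval $[t_0, t_0 + h(v_j))$ is contained in $J$, and its indicator equals $(1 - z^{v_j}) 1_{[t_0, \infty)}$. Summing (\ref{piece}) over $i$ therefore proves the claim with $g = \sum_i g_i + 1_{[t_0, \infty)}$.
\end{proof}

Let $D \in R$ be the determinant of the $d \times d$ matrix with columns $B_1, \ldots, B_d$. Setting every $z_a = 1$ turns $B_j$ into $c v_j$, and so turns $D$ into $c^d \det(v_1, \ldots, v_d)$. Thus $D \neq 0$.

Let $Z$ be any chain with $\partial Z = 0$. By Cramer's rule, $DZ = \sum_j r_j B_j$ for some $r_j \in R$. Taking boundaries and using (\ref{bdry}) gives $P \sum_j r_j (z^{v_j} - 1) = 0$. Since $R$ is an integral domain, $\sum_j r_j (1 - z^{v_j}) = 0$. By the claim,
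\[
F(DZ) = \sum_j r_j F(B_j) = \Big( \sum_j r_j (1 - z^{v_j}) \Big) g = 0,
\]
and Lemma~\ref{torsion} gives $F(Z) = 0$.

Finally, let $e$ and $f$ be any two edges. Choose a lattice point which is coordinatewise below both of them, and another which is coordinatewise above both. There are paths $\gamma$ and $\gamma'$ from the first point to the second which contain $e$ and $f$ respectively. Since $\partial(\gamma - \gamma') = 0$, we have $F(\gamma) = F(\gamma')$. For almost every $t \in I(e) \cap I(f)$, it follows that
\[
F(f)(t,e) = F(\gamma')(t,e) = F(\gamma)(t,e) = 1,
\]
that is, $e \sim_t f$. There are only countably many pairs of edges, so the rank is $1$.
\end{proof}

\begin{remark}
The claim shows that $F$ takes the same value on $B_j + z^{v_j} B_k$ and $B_k + z^{v_k} B_j$. These chains consist of two pieces of the bundle placed in either order, and they take the place of the words $vw$ and $wv$ in \cite{CP}. To pass from them to single letters, we used that the number of labels equals the rank of the group generated by the lengths $h(\delta_a)$. This is what fails for the Thue--Morse substitution and for the examples of \cite{BBJS}.
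\end{remark}

\section{Irreducible Pisot substitutions have discrete spectrum}

\begin{theorem}\label{pisot}
If $\tau$ is an irreducible Pisot substitution, then $X_\tau$ has discrete spectrum.
\end{theorem}

Let $\lambda > 1$ be the leading eigenvalue of $M$. By the Perron--Frobenius theorem, there are a positive probability vector $u$ with $Mu = \lambda u$ and a linear form $h$, positive on each $\delta_a$, with $h \circ M = \lambda h$. The rational vectors annihilated by $h$ form a proper $M$-invariant subspace of $\mathbb{Q}^d$, which is zero by irreducibility. So $h$ is a height function. The same argument for the transpose of $M$ shows that the coordinates of $u$ are rationally independent.

If $\gamma$ is the path which starts at $p$ and spells $w$, let $\tau\gamma$ be the path which starts at $Mp$ and spells $\tau(w)$. Then $I(\tau\gamma) = \lambda I(\gamma)$. For $e = (p,a)$ and $n \geq 1$, each vertex of $\tau^n e$ has the form $M^n p + \sum_{j<n} M^j q_j$, where the $q_j$ are abelianizations of prefixes of the words $\tau(b)$. The map induced by $M$ on $\R^d / \R u$ has spectral radius less than $1$. Hence there is a constant $K$ such that
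\begin{equation}\label{near}
\begin{gathered}
\text{for every edge $e$ and all sufficiently large $n$,} \\
\text{the vertices of $\tau^n e$ are within distance $K$ of $\R u$.}
\end{gathered}
\end{equation}
Taking $p = 0$ also shows that $X_\tau$ is balanced.

For edges $e, f$ over $t$, define $e \sim_t f$ to mean that $(\tau^n e)(\lambda^n t) = (\tau^n f)(\lambda^n t)$ for some $n \geq 0$. Equality then holds for all larger $n$, so this is an equivalence relation. The set of such $t$ is a countable union of intervals, and $\tau^n(e + m) = \tau^n e + M^n m$, so $\sim$ is an invariant relation. By definition, for every $n$,
\begin{equation}\label{scale}
e \sim_t f \iff (\tau^n e)(\lambda^n t) \sim_{\lambda^n t} (\tau^n f)(\lambda^n t).
\end{equation}

\begin{proposition}\label{rankone}
The relation $\sim$ has rank $1$.
\end{proposition}

\begin{proof}
Take finitely many edges $e$ over a point $t$. By (\ref{near}) and Lemma~\ref{tube}, for large $n$ the number of distinct edges $(\tau^n e)(\lambda^n t)$ is at most a constant depending only on $\tau$. So the rank $c$ is finite.

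We next find a separated $c$-stack. As there are countably many stacks, there is a $c$-stack $(e_1, \ldots, e_c)$ for which the set $E$ of points of its shadow where its entries are pairwise inequivalent has positive measure. Let $t \in E$ be a Lebesgue density point of $E$, and let
\[
T_n = \big( (\tau^n e_1)(\lambda^n t), \ldots, (\tau^n e_c)(\lambda^n t) \big).
\]
By (\ref{near}) and Lemma~\ref{tube}, infinitely many $T_n$ are translates of one stack $T$. Let $\theta$ be the proportion of $I(T)$ on which the entries of $T$ are pairwise inequivalent. For each of these $n$, invariance and (\ref{scale}) show that $\theta$ is also the proportion of $\lambda^{-n} I(T_n)$ occupied by $E$. These intervals contain $t$ and their lengths tend to $0$. Hence $\theta = 1$, and $T$ is separated.

Write $T = (f_1, \ldots, f_c)$, and put $\gamma_i = \tau^n f_i$ and $J = \lambda^n I(T)$. By (\ref{scale}), the edges $\gamma_i(s)$ are pairwise inequivalent for almost every $s \in J$. For large $n$, the paths lie within distance $K$ of $\R u$, and $J$ contains the heights of at least $N(u,K,c)$ vertices of $\gamma_1$. Proposition~\ref{key} gives $c = 1$.
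\end{proof}

\begin{proof}[Proof of Theorem~\ref{pisot}]
Fix letters $a, b$, and let $\gamma, \gamma'$ be the paths from the origin which spell $ab$ and $ba$. The sets
\[
E_n = \{ t \in I(\gamma) : (\tau^n \gamma)(\lambda^n t) \neq (\tau^n \gamma')(\lambda^n t) \}
\]
decrease, and their intersection is null by Proposition~\ref{rankone}. So their measures $|E_n|$ tend to $0$.

An edge of $\tau^n \gamma$ which is not in $\tau^n \gamma'$ has its shadow inside $\lambda^n E_n$, so there are at most $\lambda^n |E_n| / \min_{a'} h(\delta_{a'})$ such edges. An edge common to both paths gives the same letter at the same position of $\tau^n(ab)$ and $\tau^n(ba)$, because its position is the sum of the coordinates of its initial vertex. These two words therefore differ in $o(\lambda^n)$ positions.

Every word $\tau^n(a)$ has length at least a positive constant times $\lambda^n$, so $\Delta(\tau^n) \to 0$. Lemma~\ref{swap}, with $Y = X_\tau$ and $\rho = \tau^n$, completes the proof.
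\end{proof}

\begin{remark}\label{coinc}
By Proposition~\ref{rankone}, whenever the shadows of $e$ and $f$ intersect, the paths $\tau^n e$ and $\tau^n f$ share an edge for some $n$. This is the geometric coincidence condition of \cite{BK}, called super coincidence in \cite{IR}. For $e = (0,a)$ and $f = (0,b)$ it is the strong coincidence condition of \cite{AI}, which therefore holds for every irreducible Pisot substitution. When $\det M = \pm 1$, geometric coincidence is known to imply that the Rauzy fractal tiles periodically and that $X_\tau$ is measurably isomorphic to a rotation of the $(d-1)$-dimensional torus (see \cite{ABBLS}).
\end{remark}

\section{Discrete spectrum for S-adic subshifts}

\begin{theorem}\label{sadic}
Let $(\tau_n)_{n \geq 0}$ be a primitive sequence of substitutions on $\A$ with nonsingular incidence matrices. Suppose that there are $C$ and $m_0 < m_1 < \cdots$ such that, for every $k$, $X^{(m_k)}$ is $C$-balanced and $(\tau_0, \ldots, \tau_{m_k - 1})$ is a suffix of $(\tau_0, \ldots, \tau_{m_{k+1} - 1})$. If the letter frequencies of $X = X^{(0)}$ are rationally independent, then $X$ is uniquely ergodic and has discrete spectrum.
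\end{theorem}

We keep these hypotheses until the theorem is proved. Up to boundedly many letters at each end, a word of $X$ is the image under $\rho_{m_0}$ of a word of $X^{(m_0)}$. So $X$ is balanced, and after enlarging $C$ we may assume that $m_0 = 0$. Let $u^{(k)}$ be the vector of letter frequencies of $X^{(m_k)}$, and let $u = u^{(0)}$. Then $M_{[0,m_k)}$ maps $\R u^{(k)}$ onto $\R u$. The suffix condition implies that every initial block of $(\tau_n)$ occurs infinitely often.

The first step replaces the contraction of $M$ on $\R^d/\R u$. A similar statement is proved in \cite{BST}.

\begin{lemma}\label{strong}
For every $p \in \Z^d$, the distance from $M_{[0,n)} p$ to $\R u$ tends to $0$.
\end{lemma}

\begin{proof}
Let $\pi$ be the linear map with $\pi(\delta_a) = \delta_a - u$. It is enough to show that $\pi(\ab(\rho_n(a))) \to 0$ for each $a$. Since $X$ is minimal and balanced, the Gottschalk--Hedlund theorem \cite{GH} gives a continuous $\phi : X \to \R^d$ with $\pi(\delta_{x_0}) = \phi(\sigma x) - \phi(x)$.

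Fix a two-letter word $bb' \in L(X)$. Call $w$ an \emph{$n$-loop} if it begins with $b'$, ends with $b$, and $bwb' \in L(X^{(n)})$. In that case $\pi(\ab(\rho_n(w))) = \phi(x') - \phi(x)$ for two points $x, x' \in X$ which both read $\rho_n(b).\rho_n(b')$ around the origin. By uniform continuity, there are $\epsilon_n \to 0$ such that
\begin{equation}\label{loops}
\|\pi(M_{[0,n)} \ab(w))\| \leq \epsilon_n \quad \text{for every $n$-loop } w.
\end{equation}

There are arbitrarily long $0$-loops, so the real span of their abelianizations contains $u$. This span is a rational subspace, and hence is $\R^d$. Choose $0$-loops $w_1, \ldots, w_d$ with linearly independent abelianizations, and then $l$ such that every $\rho_l(a)$ contains all the words $bw_ib'$.

Consider the infinitely many $n$ with $\tau_{[n,n+l)} = \rho_l$. For these $n$ the $w_i$ are $n$-loops, so (\ref{loops}) gives $\|\pi(M_{[0,n)} \delta_a)\| = O(\epsilon_n)$ for all $a$. Moreover, $bb'$ occurs in the points of $X^{(n)}$ with gaps bounded independently of $n$. Any $v \in L(X^{(n)})$ thus becomes an $n$-loop or the empty word after deleting boundedly many letters at its ends. Hence $\|\pi(\ab(\rho_n(v)))\| = O(\epsilon_n)$, uniformly in $v$. Taking $v = \tau_{[n,n')}(a)$ for all $n' > n$ proves the lemma.
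\end{proof}

By the suffix condition, the substitution $\eta_j = \tau_{m_k - j}$, for $j \geq 1$, is the same for all $k$ with $m_k \geq j$. We will apply $\eta_1, \eta_2, \ldots$ in this order. Note that
\begin{equation}\label{reverse}
\eta_{j'} \circ \cdots \circ \eta_{j+1} = \tau_{[m_k - j',\, m_k - j)} \qquad (0 \leq j < j' \leq m_k).
\end{equation}
Let $N_j$ be the incidence matrix of $\eta_j$. For each $j \geq 0$ take a copy of the set of edges, which we call \textbf{depth $j$}. A path at depth $j-1$ which starts at $p$ and spells $w$ is sent to the path at depth $j$ which starts at $N_j p$ and spells $\eta_j(w)$. Iterating this defines the \textbf{image} of a path at every greater depth.

Let $e = (p,a)$ be an edge at depth $j$, and fix $i \geq 0$. By (\ref{reverse}), for large $k$ the image of $e$ at depth $m_k - m_i$ starts at $M_{[0,m_i)}^{-1} M_{[0,m_k - j)} p$ and spells a word of $X^{(m_i)}$. So Lemma~\ref{strong} shows that
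\begin{equation}\label{near2}
\begin{gathered}
\text{for all sufficiently large $k$, the image of $e$ at depth $m_k - m_i$} \\
\text{lies within distance $C+1$ of $\R u^{(i)}$.}
\end{gathered}
\end{equation}

Let $L_k = \max_a |\rho_{m_k}(a)|$. Nonsingular matrices have no zero row, so $|\rho_{m_k - j}(a)| \leq L_k$. By a diagonal argument, there is an infinite set $\mathcal{K}$ of indices such that all the limits
\begin{equation}\label{heights}
h_j(\delta_a) = \lim_{k \in \mathcal{K}} \frac{|\rho_{m_k - j}(a)|}{L_k}
\end{equation}
exist. They define linear forms with $h_j \circ N_j = h_{j-1}$ and $\max_a h_0(\delta_a) = 1$.

\begin{lemma}\label{hj}
Each $h_j$ is a height function, and $\max_a h_j(\delta_a) \to 0$.
\end{lemma}

\begin{proof}
The forms $h_j$ are nonzero and have nonnegative coefficients, and $h_j = h_{m_k} \circ M_{[0,m_k - j)}$. This matrix is positive for large $k$, so $h_j(\delta_a) > 0$ for all $j$ and $a$. The numbers $\max_a h_j(\delta_a)$ are nonincreasing in $j$. They tend to $0$ because $h_0 = h_{m_k} \circ M_{[0,m_k)}$ and the entries of this matrix tend to infinity.

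Suppose that $h_j(p) = 0$ for some nonzero $p \in \Z^d$. Then $M_{[0,m_k - j)} p$ is a nonzero integer vector annihilated by $h_{m_k}$, so it has both a positive and a negative coordinate. Its distance from $\R u$ is thus at least $1$ for all large $k$, contradicting Lemma~\ref{strong}.
\end{proof}

We use $h_j$ to define shadows at depth $j$, so that a path and its images have the same shadow. Declare two edges over $t$ at depth $j$ equivalent if their images at some depth have the same edge over $t$. As before, this gives an invariant relation at each depth $j$, whose rank we denote by $c_j$. Two edges are equivalent at $t$ if and only if the edges over $t$ of their images at any given depth are equivalent.

\begin{proposition}\label{rankone2}
For every $j$, $c_j = 1$.
\end{proposition}

\begin{proof}
Apply (\ref{near2}) with $i = 0$, and Lemma~\ref{tube} with $\kappa = \min_a u_a$. As in the proof of Proposition~\ref{rankone}, this bounds $c_j$, and the bound is independent of $j$. Let $c = \max_j c_j$.

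\begin{claim}
There is a separated $c$-stack at depth $0$.
\end{claim}

\begin{proof}
Choose $j$ with $c_j = c$, and a $c$-stack at depth $j$ whose entries are pairwise inequivalent on a set $E$ of positive measure. Let $t \in E$ be a density point of $E$. For each $i$, choose $k$ so large that $n_i := m_k - m_i > i + j$ and (\ref{near2}) holds for all $c$ entries. Let $T_i$ be the stack formed by the edges over $t$ of their images at depth $n_i$. The intervals $I(T_i)$ contain $t$, and their lengths tend to $0$ by Lemma~\ref{hj}.

We have $\eta_{n_i + r} = \tau_{m_i - r} = \eta_r$ for $1 \leq r \leq m_i$. In particular,
\[
h_{n_i} = h_{n_i + m_i} \circ M_{[0,m_i)} \quad \text{and} \quad h_0 = h_{m_i} \circ M_{[0,m_i)}.
\]
The number of disjoint occurrences in $M_{[0,m_i)}$ of a fixed block with positive product tends to infinity. A positive matrix maps the positive cone to a set of finite diameter in Hilbert's projective metric and is a strict contraction, and the other factors do not expand this metric \cite{Bir}. It follows that
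\begin{equation}\label{conv}
h_{n_i} / \max_a h_{n_i}(\delta_a) \to h_0.
\end{equation}
So Lemma~\ref{tube} applies to $h_{n_i}$ and $u^{(i)}$ with $\kappa$ independent of $i$. After passing to a subsequence, all the $T_i$ are translates of a single tuple $T = ((q_1,a_1), \ldots, (q_c,a_c))$.

Regard $T$ as a tuple at depth $0$. Since $T_i$ is a stack, $h_{n_i}(q_s + \delta_{a_s} - q_{s'}) > 0$ for all $s, s'$. These integer vectors are therefore nonzero, and (\ref{conv}) and the injectivity of $h_0$ give the same strict inequalities for $h_0$. Thus $T$ is a stack at depth $0$.

Suppose that $T$ is not separated. Then at some depth $r$, the images of two of its entries share an edge whose shadow covers a positive proportion $\theta$ of $I(T)$. Once $m_i \geq r$, the images at depth $n_i + r$ of the corresponding entries of $T_i$ share a translate of this edge. We have
\[
h_{n_i + r} = h_{n_i} \circ (N_r \cdots N_1)^{-1} \quad \text{and} \quad h_r = h_0 \circ (N_r \cdots N_1)^{-1},
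\]
so by (\ref{conv}) the proportion of $I(T_i)$ covered by the shadow of this translate tends to $\theta$. That part of $I(T_i)$ is disjoint from $E$, which contradicts the choice of $t$.
\end{proof}

Let $T$ be the stack from the claim, let $J = I(T)$, and let $\gamma_1, \ldots, \gamma_c$ be the images of its entries at depth $m_k$. Their edges over almost every point of $J$ are pairwise inequivalent, so $c_{m_k} = c$. For large $k$, the paths lie within distance $C+1$ of $\R u$ by (\ref{near2}), and $J$ contains the heights of at least $N(u, C+1, c)$ vertices of $\gamma_1$ by Lemma~\ref{hj}. Proposition~\ref{key}, applied with the height function $h_{m_k}$, gives $c = 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sadic}]
Each point of $X$ is a concatenation of the blocks $\rho_{m_k}(a)$, and by balance these occur with uniform frequencies $u^{(k)}_a$. At most $|w|$ occurrences of a word $w$ cross any one boundary between blocks, and the lengths of the blocks tend to infinity with $k$. So every word has a uniform frequency, and $X$ is uniquely ergodic.

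Fix letters $a, b$ and $\epsilon > 0$, and let $\gamma, \gamma'$ be the paths from the origin at depth $0$ which spell $ab$ and $ba$. Since $c_0 = 1$, there is a depth $j$ at which the edges of the image of $\gamma$ that are not in the image of $\gamma'$ have shadows of total length less than $\epsilon$. Let $a_1, \ldots, a_s$ be the labels of these edges.

By (\ref{reverse}), $\rho_{m_k} = \rho_{m_k - j} \circ \eta_j \circ \cdots \circ \eta_1$ for large $k$. An edge common to the two images yields the same block at the same position in $\rho_{m_k}(ab)$ and $\rho_{m_k}(ba)$. Hence these words differ in at most $\sum_{r=1}^s |\rho_{m_k - j}(a_r)|$ positions. By (\ref{heights}), this is less than $\epsilon L_k$ for all large $k \in \mathcal{K}$.

Along $\mathcal{K}$ we also have $\min_a |\rho_{m_k}(a)| / L_k \to \min_a h_0(\delta_a) > 0$. Therefore $\Delta(\rho_{m_k}) \to 0$ along $\mathcal{K}$, and Lemma~\ref{swap} applies with $Y = X^{(m_k)}$.
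\end{proof}

\begin{corollary}\label{ae}
Let $\mathcal{S}$ be a finite set of substitutions on $\A$ with nonsingular incidence matrices. Let $\nu$ be an ergodic shift-invariant probability measure on $\mathcal{S}^{\mathbb{N}}$ for which $M_{[0,l)}$ is positive with positive probability, for some $l$. Suppose that the second Lyapunov exponent of the products $M_{[0,n)}$, counted with multiplicity, is negative. Then for $\nu$-almost every sequence, $X^{(0)}$ is uniquely ergodic and has discrete spectrum.
\end{corollary}

\begin{proof}
Almost every sequence contains infinitely many positive blocks, and so is primitive. The top exponent is nonnegative. By Oseledets' theorem, the vectors $w$ for which $w^{\mathsf T} M_{[0,n)}$ decays exponentially almost surely form a hyperplane $H$.

Choose a probability vector $u$ in the intersection of the nested cones $M_{[0,n)} [0,\infty)^d$. It is the image under each $M_{[0,n)}$ of a vector of norm at most $1$, so $H = u^\perp$. Thus the columns of $M_{[0,n)}$ approach $\R u$ exponentially fast. Each prefix of a word $\rho_m(a)$ is a concatenation of words $\rho_n(b)$ in which each $n$ is used boundedly many times. Hence $X^{(0)}$ is balanced, with letter frequencies $u$. Since the matrices are nonsingular and integral, $H$ contains no nonzero integer vector, and so these frequencies are rationally independent.

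For an integer $C$ and a block $W \in \mathcal{S}^m$, consider the set of sequences which begin with $W$ and for which $X^{(m)}$ is $C$-balanced. There are countably many such sets. By Poincar\'e recurrence, almost every sequence returns under the shift to each of them that contains it. Start with $m_0 = 0$ and with $C$ such that $X^{(0)}$ is $C$-balanced. Given $m_k$, take a return time $n \geq 1$ for $W = (\tau_0, \ldots, \tau_{m_k - 1})$, and put $m_{k+1} = m_k + n$. The hypotheses of Theorem~\ref{sadic} are then satisfied.
\end{proof}

\begin{remark}\label{bst}
The main theorem of \cite{BST} concerns primitive sequences of unimodular substitutions with two properties. First, there is $C$ such that for every $l$ the block $(\tau_0, \ldots, \tau_{l-1})$ reappears at a position $n \geq 1$ with $X^{(n+l)}$ $C$-balanced. Taking $l = m_k$ and $m_{k+1} = n + l$ repeatedly produces a sequence as in Theorem~\ref{sadic}.

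Second, for each $k$, the matrix $M_{[k,n)}$ has irreducible characteristic polynomial for all large $n$. As observed in \cite{BST}, this forces rationally independent frequencies. Indeed, if $w \cdot u = 0$ with $w \in \Z^d \setminus \{0\}$, then the nonzero integer vectors $w^{\mathsf T} M_{[0,n)}$ are bounded by balance. One value occurs infinitely often, so for some $k$, infinitely many $M_{[k,n)}$ have the eigenvalue $1$.

Theorem~\ref{sadic} therefore applies to all of these sequences. The conjecture in \cite{BST} also allows recurrent sequences for which only $X^{(0)}$ is assumed to be balanced. Our proof needs the same balance constant at all the levels $m_k$, and does not cover that case.
\end{remark}

\end{document}
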